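# Semi-Streaming Matching in a Single Pass: Greedy is Optimal Even for Certifying the Size

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that no deterministic single-pass semi-streaming algorithm can estimate the *size* of a maximum matching with a constant ratio above one half. The same holds for randomized algorithms that err on one side only. Assadi, Jiang, and Xiang recently proved this threshold for *finding* a matching. We show that greedy remains optimal when the output is a single number.

Our proof starts from an arbitrary Ruzsa–Szemerédi graph with linear-size matchings, rather than from a particular construction. Hence every density bound for such graphs becomes a space lower bound for every ratio above one half. In particular, beating greedy in $n^{1+o(1)}$ space would imply a fully dynamic $(1-\varepsilon)$-approximation with $n^{o(1)}$ update time.

We do not settle estimation with constant two-sided error.

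## 1 Introduction

A semi-streaming algorithm [FKM+05] reads the edges of an $n$-vertex graph $G$ in adversarial order and keeps $n\cdot\mathrm{polylog}(n)$ bits of memory. In **one pass**, the greedy algorithm finds a matching of size at least $\mu(G)/2$, where $\mu(G)$ is the maximum matching size. After a long line of lower bounds [GKK12, Kap13, Kap21, AJX26a], Assadi, Jiang, and Xiang [AJX26b] proved that no larger constant can be achieved.

Their argument shows that the algorithm cannot remember the *edges* of a large matching. It does not apply to an algorithm that only reports the **size**. This distinction matters in other models. For dynamic graphs, the size can be approximated with a ratio above one half in polylogarithmic update time [Beh23, BKSW23].

In streams, the lower bounds for estimation are much weaker than those for search. Communication arguments give bounds that are at most linear in $n$ [EHL+15, BS15], even for deterministic algorithms [CK16]. The bounds of [AKL17, AS23] concern ratios close to one. For constant ratios, they become superlinear under a density hypothesis on Ruzsa–Szemerédi graphs. To our knowledge, none of these results rules out a deterministic semi-streaming estimate with a ratio slightly above one half.

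Call $\tilde\mu$ a **$\rho$-estimate** if $\rho\cdot\mu(G)\le\tilde\mu\le\mu(G)$. An algorithm has **one-sided error** if a fixed one of these two inequalities holds for every stream and every random string. Such an algorithm always certifies a lower bound on $\mu(G)$, or always certifies an upper bound. Deterministic algorithms are a special case.

> **Theorem 1.** Fix $\varepsilon,\theta>0$. Suppose a single-pass algorithm with one-sided error outputs a $(1/2+\varepsilon)$-estimate with probability at least $\theta$ on every $n$-vertex bipartite graph. Then it uses $n^{1+\Omega(1/\log\log n)}$ bits of memory.

The size of the greedy matching is a deterministic $(1/2)$-estimate, so the ratio in Theorem 1 is tight.

### 1.1 Blueprints and Ruzsa–Szemerédi Graphs

We use two combinatorial objects. The first was introduced in [AJX26a].

**Definition 1.1.** A **proper blueprint** with parameters $(P,C)$ is a bipartite graph with vertices $\mathbb L(x)$ and $\mathbb R(x)$ for $x\in[C]^P$, and edge set $\mathbb E=\mathbb E^{(1)}\sqcup\dots\sqcup\mathbb E^{(P)}$, that satisfies two constraints.

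- **Matching constraint:** $\mathbb E$ is a matching.
- **Ban constraint:** if $(\mathbb L(x),\mathbb R(y))\in\mathbb E^{(p)}$ and $z\in[C]^{P-p+1}$, then $\mathbb L(x_{<p}\circ z)$ and $\mathbb R(y_{<p}\circ z)$ are not both matched by $\mathbb E$.

Its **value** is $|\mathbb E|/C^P$.

**Theorem 2** ([AJX26b]). For every $\delta\in(0,1/2)$ there is a proper blueprint of value at least $2/3-\delta$ in which $P$ and $\log C$ are at most $\delta^{-O(1)}$.

The second object goes back to [RS78].

**Definition 1.2.** An **$(N,t,c)$-RS graph** is a bipartite graph with $N\ge2$ vertices per side whose edges are partitioned into $t$ induced matchings, each of size at least $cN$.

**Theorem 3** ([FLN+02]). There is a constant $c_0>0$ such that, for all large $N$, there is an $(N,t,c_0)$-RS graph with $t\ge N^{c_0/\log\log N}$.

The framework of [AJX26a] needs more structure than Definition 1.2 provides. It obtains that structure by modifying the geometric construction behind Theorem 3. Our main technical result shows that the definition alone suffices, for both estimation and search.

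**Theorem 4.** Fix $\varepsilon\in(0,1/2)$ and $\theta,c\in(0,1)$. There are constants $P\le\varepsilon^{-O(1)}$, $a\le\varepsilon^{-O(1/c)}$, $\zeta>0$, and $n_0$ with the following property. Suppose an $(N,t,c)$-RS graph exists and $n\ge\max(N^a,n_0)$. Then a single-pass algorithm for $n$-vertex bipartite graphs needs at least
$$\zeta\cdot n\cdot t^{1/P}$$
bits to do either of the following with probability at least $\theta$:

1. output a $(1/2+\varepsilon)$-estimate, with one-sided error;
2. output a matching of $G$ of size at least $(1/2+\varepsilon)\mu(G)$, with no restriction on its errors.

Theorem 1 follows by applying part 1 to the graph of Theorem 3 with $N=\lfloor n^{1/a}\rfloor$. The same choice in part 2 recovers the main theorem of [AJX26b].

### 1.2 Our Construction at a High Level

**Recoloring.** From an RS graph we build a set $\Omega$ with $t$ partial colorings. For each coloring, every color class can be mapped bijectively onto any other without changing a defined color in the other colorings. This is a variant of the *extended RS graphs* of [AJX26a]. What is new is that we obtain it from any RS graph, however small its constant $c$.

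**Hiding a matching.** Following the approach of [AJX26a], we expand a blueprint into a stream of $P$ phases. Each phase has $s\approx t^{1/P}$ groups of edges. One group is special, and its identity is revealed only after the phase ends. The ban constraint guarantees that all the other groups are covered by a set of size about $\mu(G)/2$.

**Hiding its size.** We split each phase into many blocks. In each block, a group contains only its edges at a small random set of left vertices. If the special sets of different blocks are independent, they together supply almost the entire hidden matching. If they nearly coincide, they supply almost nothing.

A single block looks the same in both cases. Moreover, its memory state is consistent with so many special sets that one of them is close to almost any target. We can therefore turn one case into the other without changing the memory state at the end of any block. Comparing equal sets with different sets is familiar from deterministic lower bounds for frequency moments and matching size [AMS96, CK16]. Here we do it inside the one group that the algorithm cannot identify in time, which multiplies the space bound by $s$.

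### 1.3 Further Corollaries of Our Result

**Vertex cover.** By König's theorem, Theorem 1 applies to the size of a minimum vertex cover.

**Corollary 1.3.** For every fixed $\varepsilon>0$, no single-pass semi-streaming algorithm with one-sided error estimates the minimum vertex cover size of bipartite graphs within a factor $2-\varepsilon$ with constant probability.

**The space needed to beat one half.** Taking $n=\lceil N^a\rceil$ in Theorem 4 gives the following.

**Corollary 1.4.** Suppose that, for some constants $c,\sigma>0$, there are $(N,t,c)$-RS graphs with $t\ge N^\sigma$ for infinitely many $N$. Then both tasks in Theorem 4 need $\Omega\big(n^{1+\sigma\varepsilon^{O(1/c)}}\big)$ space for infinitely many $n$.

In the other direction, any constant gain over greedy in almost-linear space would lead to an approximation scheme for dynamic graphs.

**Corollary 1.5.** Suppose one of the tasks in Theorem 4 can be solved in $n^{1+o(1)}$ space for some constants $\varepsilon,\theta>0$. Then, for every fixed $\varepsilon'>0$, a $(1-\varepsilon')$-approximate matching of a fully dynamic graph can be maintained in $n^{o(1)}$ amortized update time.

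Corollary 1.5 uses the algorithm of [AKK25] and is proved in Appendix A.

**What remains open.** Our results fall short of a full answer in two ways. First, Theorem 1 does not cover algorithms that may err on both sides with constant probability. The restriction is essential to our proof, since a small random sample of vertices distinguishes our two hard distributions. Second, we do not construct denser RS graphs, so the polynomial bound in Corollary 1.4 is conditional.

## 2 Preliminaries

**Notation.** We write $[k]=\{1,\dots,k\}$. For a tuple $x$, the prefixes of lengths $p-1$ and $p$ are $x_{<p}$ and $x_{\le p}$. The symbol $\circ$ denotes concatenation. The distance between two sets is the size of their symmetric difference. The logarithm $\log$ is base two, and $\mathbf I$ denotes mutual information.

**The model.** An algorithm with $S$ bits of memory has at most $2^S$ states. Its next state depends on its current state, the arriving edge, and a random string that is not charged to its memory. Its output depends on its final state and the random string. Running time is unrestricted. All our streams describe simple graphs and contain each edge once.

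We use two standard facts. The first is the blowing-up lemma.

**Fact 2.1.** Let $\beta$ be a product distribution on the subsets of an $m$-element set, and let $\beta(\mathcal A)\ge e^{-\xi^2m/2}$. Then $T\sim\beta$ is within distance $\xi m$ of a member of $\mathcal A$ with probability at least $1-e^{-\xi^2m/2}$.

*Proof.* Let $d(T)$ be the distance from $T$ to $\mathcal A$, and let $\bar d$ be its mean. Changing one element changes $d$ by at most one. McDiarmid's inequality [McD89] gives $\beta(\mathcal A)\le e^{-2\bar d^{\,2}/m}$, so $\bar d\le\xi m/2$. Its upper tail then gives $\Pr(d(T)>\xi m)\le e^{-\xi^2m/2}$. ∎

**Fact 2.2.** Let $\mathcal P,\mathcal Q$ be distributions, and let $\mathcal Q(\mathcal E)\le2^{-u}$ for an event $\mathcal E$ and some $u>0$. Then
$$\mathcal P(\mathcal E)\le\frac{\mathrm{KL}(\mathcal P\,\|\,\mathcal Q)+1}{u}.$$

This is the data processing inequality applied to the indicator of $\mathcal E$.

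## 3 Recoloring from Induced Matchings

The next lemma is the only place where we use the RS graph.

**Lemma 3.1.** Suppose an $(N,t,c)$-RS graph exists. Let $C\ge1$ and $\eta\in(0,1/2)$. There are

- a set $\Omega$ of size at most $(2NC)^{(2/\eta)^{O(1/c)}}$,
- maps $f_i:\Omega\to[C]\cup\{*\}$ for $i\in[t]$, and
- bijections $\pi_{i,u,u'}:f_i^{-1}(u)\to f_i^{-1}(u')$ for $i\in[t]$ and $u,u'\in[C]$,

with the following properties.

1. **Balance.** For some $\kappa\ge1-\eta$, we have $|f_i^{-1}(u)|=\kappa|\Omega|/C$ for all $i\in[t]$ and $u\in[C]$.
2. **Preservation.** Let $\omega'=\pi_{i,u,u'}(\omega)$ and $j\ne i$. If neither $f_j(\omega)$ nor $f_j(\omega')$ is $*$, then $f_j(\omega)=f_j(\omega')$.

The proof has two steps. We first make each matching cover almost all of one side, at the price of covering little of the other. We then combine many vertices from the poorly covered side into a single element of $\Omega$.

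### 3.1 Proof of Lemma 3.1

Let $L,R$ be the sides of the RS graph, and let $M_1,\dots,M_t$ be its matchings. Delete edges so that every matching has exactly $\lceil cN\rceil$ edges; they remain induced. Let $A_i\subseteq L$ and $B_i\subseteq R$ be the endpoints of $M_i$.

**Covering one side.** Put
$$k=\lceil c^{-1}\ln(2/\eta)\rceil,\qquad \mathcal X=L^k,\qquad \mathcal Y=(L\sqcup R)^k.$$
Let $X_i$ be the set of tuples in $\mathcal X$ with at least one coordinate in $A_i$. For $x\in X_i$, obtain $\phi_i(x)\in\mathcal Y$ by replacing *every* coordinate in $A_i$ with its partner in $M_i$.

The map $\phi_i$ is injective. Let $Y_i$ be its image. In a tuple of $Y_i$, each coordinate lies in $L\setminus A_i$ or in $B_i$. The following two fractions do not depend on $i$:
$$\frac{|X_i|}{|\mathcal X|}\ge1-(1-c)^k\ge1-\frac\eta2,\qquad g:=\frac{|Y_i|}{|\mathcal Y|}=2^{-k}\frac{|X_i|}{|\mathcal X|}\ge2^{-k-1}.$$

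**Claim 3.2.** If $i\ne j$ and $x\in X_i\cap X_j$, then $\phi_i(x)\notin Y_j$.

*Proof.* Choose a coordinate $\ell$ with $x_\ell\in A_j$. If $x_\ell\notin A_i$, this coordinate is unchanged by $\phi_i$. No tuple of $Y_j$ has a coordinate in $A_j$, so we are done.

If $x_\ell\in A_i$, the coordinate becomes its partner in $M_i$. That partner is not in $B_j$, because $M_j$ is induced and shares no edge with $M_i$. Again $\phi_i(x)\notin Y_j$. ∎

**The colorings.** Put
$$K=\lceil2^{k+1}\ln(2/\eta)\rceil,\qquad \Omega=\mathcal X\times(\mathcal Y\times[C])^K.$$
An element $\omega$ consists of a tuple $x$ and a list of entries $(y_1,u_1),\dots,(y_K,u_K)$.

Set $f_i(\omega)=*$ if $x\notin X_i$ or if no $y_\ell$ lies in $Y_i$. Otherwise, let $\ell$ be the first index with $y_\ell\in Y_i$, and set $f_i(\omega)=u_\ell$.

Balance holds with
$$\kappa=\frac{|X_i|}{|\mathcal X|}\big(1-(1-g)^K\big)\ge(1-\eta/2)^2\ge1-\eta.$$
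Also $|\Omega|\le(2NC)^{2kK}$ and $2kK\le(2/\eta)^{O(1/c)}$, which gives the size bound.

**The bijections.** Let $f_i(\omega)=u$, and let $\ell$ be the index that determines this color. Define $\omega'=\pi_{i,u,u'}(\omega)$ by two simultaneous replacements:
$$x\ \mapsto\ x':=\phi_i^{-1}(y_\ell),\qquad (y_\ell,u)\ \mapsto\ (\phi_i(x),u').$$
We have $x'\in X_i$, and $\ell$ is still the first index whose tuple lies in $Y_i$. Thus $f_i(\omega')=u'$. Applying $\pi_{i,u',u}$ undoes both replacements, so the map is a bijection.

For preservation, suppose $j\ne i$ and neither $f_j(\omega)$ nor $f_j(\omega')$ is $*$. Then $x$ and $x'$ both lie in $X_i\cap X_j$. By Claim 3.2, neither $\phi_i(x)$ nor $\phi_i(x')=y_\ell$ lies in $Y_j$. So entry $\ell$ is skipped when evaluating $f_j$ on both $\omega$ and $\omega'$. All other entries are identical, and the two colors agree. This proves Lemma 3.1. ∎

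## 4 The Hard Streams

### 4.1 Setup

Fix the data of Theorem 4 and let $\delta=\varepsilon/10$. Take a proper blueprint from Theorem 2, with parameters $(P,C)$ and value $\nu\ge2/3-\delta$. Define
$$
\begin{aligned}
\alpha&:=\delta/P &&\text{(density of the random sets)},\\
Q&:=\lceil\alpha^{-1}\ln(1/\alpha)\rceil &&\text{(blocks per phase)},\\
B&:=PQ &&\text{(number of blocks)},\\
\xi&:=\delta/B &&\text{(allowed change in one set)},\\
s&:=\lfloor t^{1/P}\rfloor &&\text{(groups per block)}.
\end{aligned}
$$
Apply Lemma 3.1 with $\eta=\alpha$. Choose $a\le\varepsilon^{-O(1/c)}$ so that $4B|\Omega|^P\le N^a$.

Let $h=\lfloor n/(4B|\Omega|^P)\rfloor$, which is at least one. The set of **sites** is $V=\Omega^P\times[h]$. Its size $m$ satisfies
$$\frac n{8B}\le m\le\frac n{4B}.$$
Taking $n_0$ large makes $m$ as large as needed in terms of the constants.

For each $q\in[P]$, fix an injection from $[s]^q$ into $[t]$. We use it to index the colorings and bijections of Lemma 3.1 by tuples.

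**Definition 4.1.** For $J\in[s]^P$ and a site $v=(\omega_1,\dots,\omega_P,r)$, the **$J$-type** of $v$ is
$$\big(f_{J_{\le1}}(\omega_1),\dots,f_{J_{\le P}}(\omega_P)\big).$$
It is undefined if some coordinate is $*$.

For $x,y\in[C]^P$, let $\Pi_{J,x,y}$ apply $\pi_{J_{\le q},x_q,y_q}$ to $\omega_q$ for each $q\in[P]$, and leave $r$ unchanged. This is a bijection from the sites of $J$-type $x$ to the sites of $J$-type $y$. By balance, each type has exactly $(\kappa/C)^Pm$ sites.

### 4.2 The Construction

The graph has a left and a right copy of $V\times\mathbb Z_B$. Each of these $2mB$ vertices also has a private pendant vertex on the opposite side. We add isolated vertices to reach $n$.

Block $b\in[B]$ belongs to **phase** $p(b)=\lceil b/Q\rceil$. An **input** $(J^\star,Z)$ consists of

- an index $J^\star\in[s]^P$, and
- for each block $b$, a tuple $Z_b=(Z_{b,1},\dots,Z_{b,s})$ of subsets of $V$.

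The **special set** of block $b$ is $Z_b^\star:=Z_{b,J^\star_{p(b)}}$.

A left site is **open** if its $J^\star$-type is some $x$ for which $\mathbb L(x)$ is matched in the blueprint. Open right sites are defined using $\mathbb R(x)$. A vertex $(v,i)$ is open if its site is open on that side, and **closed** otherwise.

The stream consists of blocks $1,\dots,B$, followed by a final block.

- **Block $b$, in phase $p$.** Consider every $J\in[s]^P$ with $J_{<p}=J^\star_{<p}$, every edge $(\mathbb L(x),\mathbb R(y))\in\mathbb E^{(p)}$, and every site $v\in Z_{b,J_p}$ of $J$-type $x$. For each $i\in\mathbb Z_B$, include the edge from the left vertex $(v,i)$ to the right vertex $(\Pi_{J,x,y}(v),\,i+b)$. The distinct edges obtained arrive once each, in a fixed order.
- **Final block.** Join each closed vertex to its pendant vertex.

Different blocks use different shifts modulo $B$, so the graph is simple. We will repeatedly use that **block $b$ depends only on $J^\star_{<p(b)}$ and $Z_b$**, and that the final block depends only on $J^\star$.

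**Claim 4.2.** If an edge of block $b$ joins two open vertices, then its left site lies in $Z_b^\star$.

*Proof.* Let $p=p(b)$, and suppose the edge is generated by $J$ and $(\mathbb L(x),\mathbb R(y))\in\mathbb E^{(p)}$. Its left site lies in $Z_{b,J_p}$, so it suffices to rule out $J_p\ne J_p^\star$.

Suppose $J_p\ne J_p^\star$. Both endpoints are open, so their $J^\star$-types $x',y'$ are defined.

For $q<p$, we have $J_{\le q}=J^\star_{\le q}$. Hence $x'_q=x_q$ and $y'_q=y_q$.

For $q\ge p$, we have $J_{\le q}\ne J^\star_{\le q}$. Preservation gives $x'_q=y'_q$.

Thus $x'=x_{<p}\circ z$ and $y'=y_{<p}\circ z$ for a common suffix $z$. The ban constraint says that one of the two endpoints is closed, a contradiction. ∎

### 4.3 Matching Size Calculation

The fraction of open sites on each side is
$$\lambda:=\nu\kappa^P\ge(2/3-\delta)(1-\delta)\ge2/3-2\delta.$$
Put $w=2(1-\lambda)$. There are exactly $wmB$ closed vertices.

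For a vector $T=(T_1,\dots,T_B)$ of subsets of $V$, define two quantities:

- $\mathrm{span}(T)$ is the number of sites in $\bigcup_bT_b$;
- $\mathrm{miss}(T)$ is the number of sites that, for at least one phase, belong to none of the sets $T_b$ of that phase.

**Lemma 4.3.** For every input, the resulting graph $G$ satisfies
$$(w+\lambda)m-\mathrm{miss}(Z^\star)\ \le\ \frac{\mu(G)}B\ \le\ wm+\mathrm{span}(Z^\star).$$

*Proof.* By Claim 4.2, the closed vertices and the left vertices with sites in $\bigcup_bZ_b^\star$ form a vertex cover. This proves the upper bound.

For the lower bound, start with all $wmB$ pendant edges. Let $v$ be an open left site that is not counted by $\mathrm{miss}(Z^\star)$. Let $x$ be its $J^\star$-type, and let $(\mathbb L(x),\mathbb R(y))\in\mathbb E^{(p)}$ be the blueprint edge at $\mathbb L(x)$.

Some block of phase $p$ has $v$ in its special set. With $J=J^\star$, that block perfectly matches the $B$ vertices over $v$ to the $B$ vertices over the open right site $\Pi_{J^\star,x,y}(v)$. Add these edges.

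Distinct sites $v$ give distinct right sites, because the blueprint is a matching and each $\Pi_{J^\star,x,y}$ is a bijection. We therefore add at least $B(\lambda m-\mathrm{miss}(Z^\star))$ disjoint edges between open vertices. ∎

Define the thresholds
$$\mu_{\rm lo}:=(w+3\delta)mB,\qquad \mu_{\rm hi}:=(w+\lambda-3\delta)mB.$$
Since $w\le\lambda+6\delta$, we have $2\mu_{\rm lo}\le\mu_{\rm hi}+15\delta mB$. Since $w+\lambda\ge1$ and $\delta<1/20$, we also have $\mu_{\rm hi}\ge0.85\,mB$. Consequently,
$$\mu_{\rm lo}\le\Big(\frac12+\frac{7.5\,\delta}{0.85}\Big)\mu_{\rm hi}<\Big(\frac12+\varepsilon\Big)\mu_{\rm hi}.\tag{1}$$

**The two distributions.** Let $\beta$ be the distribution on subsets of $V$ that includes each site independently with probability $\alpha$. In both input distributions, $J^\star$ is uniform and independent of $Z$.

- In $\mathcal D_{\rm spread}$, all the sets $Z_{b,j}$ are independent samples of $\beta$.
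- In $\mathcal D_{\rm packed}$, we sample $Z_1\sim\beta^s$ and set $Z_b=Z_1$ for every block $b$.

In both distributions, each $Z_b$ has law $\beta^s$ and each $Z_b^\star$ has law $\beta$.

**Claim 4.4.** Each of the following holds with probability at least $1-e^{-2\delta^2m}$:

- under $\mathcal D_{\rm spread}$, $\mathrm{miss}(Z^\star)\le2\delta m$, and hence $\mu(G)\ge\mu_{\rm hi}$;
- under $\mathcal D_{\rm packed}$, $\mathrm{span}(Z^\star)\le2\delta m$, and hence $\mu(G)\le\mu_{\rm lo}$.

*Proof.* Condition on $J^\star$. Different sites are then independent.

Under $\mathcal D_{\rm spread}$, a site is missed with probability at most $P(1-\alpha)^Q\le P\alpha=\delta$. Under $\mathcal D_{\rm packed}$, every special set is one of the $P$ sets $Z_{1,J_p^\star}$. A site lies in their union with probability at most $P\alpha=\delta$.

Now apply Hoeffding's inequality and Lemma 4.3. ∎

## 5 The Lower Bounds

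Put $\gamma=\theta/(8B)$. We show that neither task in Theorem 4 can be solved with
$$S\le\frac{\gamma\xi^2}{8}\cdot sm\tag{2}$$
bits. Since $s\ge t^{1/P}/2$ and $m\ge n/(8B)$, this proves the theorem with $\zeta=\gamma\xi^2/(128B)$.

For a deterministic algorithm, let $\sigma_0$ be its initial state and $\sigma_b$ its state after block $b$. Its output is a function of $\sigma_B$ and $J^\star$.

### 5.1 Estimating the Size

**Lemma 5.1.** Fix a deterministic algorithm satisfying (2), and sample $(J^\star,Z)$ from either distribution. With probability at least $1-\theta/4$, there are inputs $(J^\star,Z^+)$ and $(J^\star,Z^-)$ such that:

- the algorithm gives the same output on all three inputs;
- the graph of $(J^\star,Z^+)$ has matching size at least $\mu_{\rm hi}$;
- the graph of $(J^\star,Z^-)$ has matching size at most $\mu_{\rm lo}$.

*Proof.* Fix a block $b$, and let $p=p(b)$. Let $\mathcal K_b$ be the set of all tuples of $s$ subsets that, used as block $b$ with the prefix $J^\star_{<p}$, take the algorithm from $\sigma_{b-1}$ to $\sigma_b$. In particular, $Z_b\in\mathcal K_b$. Let $\mathcal K_{b,j}$ be the projection of $\mathcal K_b$ onto its $j$-th coordinate.

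**The set $\mathcal K_b$ is large.** Condition on $J^\star_{<p}$. There are at most $2^{2S}$ possibilities for $\mathcal K_b$, one for each pair of states. The union of those with $\beta^s$-measure below $\gamma2^{-2S}$ has measure at most $\gamma$. Since $Z_b$ has law $\beta^s$, with probability at least $1-\gamma$ we have
$$\beta^s(\mathcal K_b)\ge\gamma2^{-2S}.$$

**Its special projection is large.** Suppose this inequality holds. A set is contained in the product of its projections, so
$$\sum_{j=1}^s\log\frac1{\beta(\mathcal K_{b,j})}\le2S+\log\frac1\gamma.$$
The set $\mathcal K_b$ is determined by $J^\star_{<p}$ and $Z$. The coordinate $J_p^\star$ is uniform and independent of both. By Markov's inequality, with probability at least $1-\gamma$ over $J_p^\star$,
$$\log\frac1{\beta(\mathcal K_{b,J_p^\star})}\le\frac{2S+\log(1/\gamma)}{\gamma s}\le\frac{\xi^2m}2.$$
The last step uses (2) and that $m$ is large.

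Take a union bound over the blocks. With probability at least $1-2B\gamma=1-\theta/4$,
$$\beta\big(\mathcal K_{b,J^\star_{p(b)}}\big)\ge e^{-\xi^2m/2}\qquad\text{for every }b\in[B].\tag{3}$$
Fix an input for which (3) holds.

**Moving the special sets.** Let $T$ be the vector of special sets in a fresh sample from $\mathcal D_{\rm packed}$. Each $T_b$ has law $\beta$. By (3), Fact 2.1, and Claim 4.4, the following two conditions hold together with probability at least $1-Be^{-\xi^2m/2}-e^{-2\delta^2m}>0$:

- $\mathrm{span}(T)\le2\delta m$;
- every $T_b$ is within distance $\xi m$ of a member of $\mathcal K_{b,J^\star_{p(b)}}$.

Fix such a $T$. For each $b$, choose $Z_b^-\in\mathcal K_b$ whose special coordinate is within distance $\xi m$ of $T_b$. Its other coordinates may be arbitrary, since Lemma 4.3 does not depend on them.

The new special sets have span at most $2\delta m+B\xi m=3\delta m$. By Lemma 4.3, the new graph has matching size at most $\mu_{\rm lo}$. By the definition of $\mathcal K_b$ and induction on $b$, the algorithm passes through the same states $\sigma_0,\dots,\sigma_B$. The final block is unchanged, so the output is the same.

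To obtain $Z^+$, repeat this step with $T$ taken from $\mathcal D_{\rm spread}$, using $\mathrm{miss}$ in place of $\mathrm{span}$. The new special sets miss at most $3\delta m$ sites, so the matching size is at least $\mu_{\rm hi}$. ∎

**Proof of Theorem 4, part 1.** Let $\rho=1/2+\varepsilon$, and suppose an algorithm satisfying (2) exists. There are two cases.

*The output is always at most $\mu(G)$.* By averaging, fix a random string for which the algorithm succeeds with probability at least $\theta$ over $\mathcal D_{\rm spread}$. For large $m$, some input satisfies all three of the following: the algorithm succeeds, $\mu(G)\ge\mu_{\rm hi}$ (Claim 4.4), and the conclusion of Lemma 5.1 holds.

By (1), the output on this input is at least $\rho\mu_{\rm hi}>\mu_{\rm lo}$. The algorithm gives the same output on $(J^\star,Z^-)$, whose matching size is at most $\mu_{\rm lo}$. This contradicts the one-sided guarantee.

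*The output is always at least $\rho\mu(G)$.* Apply the same reasoning to $\mathcal D_{\rm packed}$. We obtain an input on which the output is at most $\mu_{\rm lo}<\rho\mu_{\rm hi}$. The algorithm gives the same output on $(J^\star,Z^+)$, whose matching size is at least $\mu_{\rm hi}$. This is again a contradiction. ∎

### 5.2 Finding a Matching

An algorithm for part 2 may output non-edges when it fails, so it needs a separate argument. Suppose such an algorithm satisfies (2). Fix a random string for which it succeeds with probability at least $\theta$ over $\mathcal D_{\rm spread}$. All probabilities below refer to this distribution.

**Claim 5.2.** For every block $b$, we have $\mathbf I(Z_b^\star;\sigma_B\mid J^\star)\le S/s$.

*Proof.* Let $p=p(b)$. Given $J^\star$, the state $\sigma_B$ is a function of $\sigma_b$ and the later blocks. Those blocks are independent of $(Z_b^\star,\sigma_b)$. Also, $(Z_b,\sigma_b,J^\star_{<p})$ is independent of $(J_p^\star,\dots,J_P^\star)$. Hence
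$$
\begin{aligned}
\mathbf I(Z_b^\star;\sigma_B\mid J^\star)
&\le\mathbf I(Z_b^\star;\sigma_b\mid J^\star)\\
&=\frac1s\sum_{j=1}^s\mathbf I(Z_{b,j};\sigma_b\mid J^\star_{<p})\\
&\le\frac1s\,\mathbf I(Z_b;\sigma_b\mid J^\star_{<p})\le\frac Ss.
\end{aligned}
$$
The second inequality uses the independence of $Z_{b,1},\dots,Z_{b,s}$. ∎

**Proof of Theorem 4, part 2.** Consider the output pairs that join two open vertices and have shift $b$ modulo $B$. Let $O_b$ be the set of their left sites. This set is a function of $(\sigma_B,J^\star)$. Let $\mathcal E_b$ be the event that
$$|O_b|\ge\xi m\qquad\text{and}\qquad O_b\subseteq Z_b^\star.$$

Suppose the algorithm succeeds and $\mu(G)\ge\mu_{\rm hi}$. By (1), its matching has more than $\mu_{\rm lo}$ edges. At most $wmB$ of them touch a closed vertex, so more than $3\delta mB$ join two open vertices. Each site has $B$ left vertices. Therefore $\sum_b|O_b|\ge3\delta m$, and some $|O_b|$ is at least $\xi m$. By Claim 4.2, $O_b\subseteq Z_b^\star$. Thus some $\mathcal E_b$ occurs.

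If $Z_b^\star$ were a sample of $\beta$ independent of $(\sigma_B,J^\star)$, the event $\mathcal E_b$ would have probability at most $\alpha^{\xi m}\le2^{-\xi m}$. The KL divergence between the true distribution and this independent one is $\mathbf I(Z_b^\star;\sigma_B\mid J^\star)$. Fact 2.2 and Claim 5.2 give
$$\Pr(\mathcal E_b)\le\frac{S/s+1}{\xi m}.$$
By Claim 4.4 and (2), the success probability is at most
$$e^{-2\delta^2m}+\frac{B(S/s+1)}{\xi m}\le e^{-2\delta^2m}+\frac{B\gamma\xi}8+\frac B{\xi m}.$$
For large $m$ this is less than $\theta$, a contradiction. This completes the proof of Theorem 4. ∎

## References

- **[AJX26a]** S. Assadi, M. Jiang, M. Xiang. Semi-streaming matching in a single pass I: A new framework for lower bounds via blueprints. STOC 2026. arXiv:2607.14644.
- **[AJX26b]** S. Assadi, M. Jiang, M. Xiang. Semi-streaming matching in a single pass II: Greedy is optimal. arXiv:2607.14656.
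- **[AKK25]** S. Assadi, S. Khanna, P. Kiss. Improved bounds for fully dynamic matching via ordered Ruzsa–Szemerédi graphs. SODA 2025.
- **[AKL17]** S. Assadi, S. Khanna, Y. Li. On estimating maximum matching size in graph streams. SODA 2017.
- **[AMS96]** N. Alon, Y. Matias, M. Szegedy. The space complexity of approximating the frequency moments. STOC 1996.
- **[AS23]** S. Assadi, J. Sundaresan. Hidden permutations to the rescue: Multi-pass streaming lower bounds for approximate matchings. FOCS 2023.
- **[Beh23]** S. Behnezhad. Dynamic algorithms for maximum matching size. SODA 2023.
- **[BG24]** S. Behnezhad, A. Ghafari. Fully dynamic matching and ordered Ruzsa–Szemerédi graphs. FOCS 2024.
- **[BKSW23]** S. Bhattacharya, P. Kiss, T. Saranurak, D. Wajc. Dynamic matching with better-than-2 approximation in polylogarithmic update time. SODA 2023.
- **[BS15]** M. Bury, C. Schwiegelshohn. Sublinear estimation of weighted matchings in dynamic data streams. ESA 2015.
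- **[CK16]** A. Chakrabarti, S. Kale. Strong fooling sets for multi-player communication with applications to deterministic estimation of stream statistics. FOCS 2016.
- **[EHL+15]** H. Esfandiari, M. Hajiaghayi, V. Liaghat, M. Monemizadeh, K. Onak. Streaming algorithms for estimating the matching size in planar graphs and beyond. SODA 2015.
- **[FKM+05]** J. Feigenbaum, S. Kannan, A. McGregor, S. Suri, J. Zhang. On graph problems in a semi-streaming model. Theoretical Computer Science, 2005.
- **[FLN+02]** E. Fischer, E. Lehman, I. Newman, S. Raskhodnikova, R. Rubinfeld, A. Samorodnitsky. Monotonicity testing over general poset domains. STOC 2002.
- **[GKK12]** A. Goel, M. Kapralov, S. Khanna. On the communication and streaming complexity of maximum bipartite matching. SODA 2012.
- **[Kap13]** M. Kapralov. Better bounds for matchings in the streaming model. SODA 2013.
- **[Kap21]** M. Kapralov. Space lower bounds for approximating maximum matching in the edge arrival model. SODA 2021.
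- **[McD89]** C. McDiarmid. On the method of bounded differences. Surveys in Combinatorics, 1989.
- **[Pra25]** K. Pratt. A note on ordered Ruzsa–Szemerédi graphs. arXiv, 2025.
- **[RS78]** I. Ruzsa, E. Szemerédi. Triple systems with no six points carrying three triangles. Combinatorics (Keszthely, 1976), 1978.

## Appendix A: From Streams to Dynamic Graphs

Following [BG24], let $\mathrm{ORS}(n,c)$ be the largest number of edge-disjoint matchings $M_1,\dots,M_t$ on $n$ vertices such that each has size at least $cn$ and each $M_i$ is induced in $M_1\cup\dots\cup M_i$.

**Theorem 5** ([AKK25]). For all constants $\varepsilon',\tau>0$ there is a constant $c>0$ such that a randomized algorithm maintains, with high probability, a $(1-\varepsilon')$-approximate matching of a fully dynamic $n$-vertex graph in amortized update time $O(n^\tau\cdot\mathrm{ORS}(n,c))$.

We also need to pass from ordered to ordinary RS graphs. The next claim is a simple case of the product argument of Pratt [Pra25].

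**Claim A.1.** If $\mathrm{ORS}(n,c)\ge t$, then an $(n^2,t,c^2)$-RS graph exists.

*Proof.* Let $M_1,\dots,M_t$ be the ordered matchings. Take ordered pairs of their vertices as the vertices of each side. Let $\widehat M_i$ join the left vertex $(x,x')$ to the right vertex $(y,y')$ whenever $xy\in M_i$ and $x'y'\in M_{t+1-i}$. This is a matching of size at least $(cn)^2$.

Suppose an edge of $\widehat M_j$, with $j\ne i$, has both endpoints among the vertices of $\widehat M_i$. If $j<i$, its first coordinates form an edge of $M_j$ inside the vertices of $M_i$, which is impossible. If $j>i$, then $t+1-j<t+1-i$, and its second coordinates give the same contradiction. So the matchings $\widehat M_i$ are edge-disjoint and induced. ∎

**Proof of Corollary 1.5.** Fix $c>0$, and consider any $(N,t,c)$-RS graph with $N$ large. Apply Theorem 4 with $n=\lceil N^a\rceil$. The assumed streaming algorithm gives
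$$\zeta\, n\, t^{1/P}\le n^{1+o(1)},$$
so $t\le N^{o(1)}$. By Claim A.1, $\mathrm{ORS}(n,c)\le n^{o(1)}$ for every constant $c$. Theorem 5 now gives amortized update time $n^{\tau+o(1)}$ for every constant $\tau>0$. Letting $\tau$ tend to zero sufficiently slowly gives update time $n^{o(1)}$. ∎
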